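\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\KV}{K_0(\mathsf{Var})}
\newcommand{\QH}{\mathsf{QH}}
\newcommand{\Bl}{\mathsf{Bl}}
\newcommand{\Spec}{\mathop{\mathsf{Spec}}\nolimits}
\newcommand{\Sym}{\mathop{\mathsf{Sym}}\nolimits}
\newcommand{\TX}{\widetilde{X}}
\newcommand{\tlt}{\tilde{t}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
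\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{On Dubrovin's conjecture for cellular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth projective variety paved by affine spaces has generically semisimple
big quantum cohomology, as the conjectures on full exceptional collections predict.
We also show that semisimplicity is invariant under $K$-equivalence and passes to free
GIT quotients by special groups.
\end{abstract}

\maketitle

\section{Introduction}

Full exceptional collections were first found on projective spaces by A.~Beilinson~\cite{Bei},
and then on Grassmannians and quadrics by M.~Kapranov~\cite{Kap}. The attempt to extend these
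results to all rational homogeneous varieties led to the constructions of A.~Kuznetsov and
A.~Polishchuk~\cite{KP} and of A.~Fonarev~\cite{Fon}, among many others. Existence in general was
established by A.~Samokhin and W.~van der Kallen~\cite{SvdK}.

A folklore conjecture says that the reason for this phenomenon is the Bruhat decomposition rather
than the group action. Call a variety \emph{cellular} if it is a finite disjoint union of locally
closed subvarieties isomorphic to affine spaces. Every smooth projective cellular variety is
expected to have a full exceptional collection. On the other hand, B.~Dubrovin~\cite{Dub}
conjectured that such a collection exists if and only if the big quantum cohomology is generically
semisimple; his Fano assumption was dropped by A.~Bayer~\cite{Bay}.
Together these two expectations give the following one.

\begin{conjecture}\label{conj}
The big quantum cohomology of a smooth projective cellular variety is generically semisimple.
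\end{conjecture}

This is known for toric varieties by the work of H.~Iritani~\cite{Ir07}. For varieties $\sG/\sP$
of arbitrary type it was proved only recently, by C.~Li, Z.~Liu, T.~Y.~Yu and C.~Zhang~\cite{LLYZ}.
Both proofs use a mirror model, which is not available for a general cellular variety.

In this paper we prove Conjecture~\ref{conj}. All varieties are over $\CC$. Let $\KV$ be the
Grothendieck ring of varieties and let $\LL=[\Aff^1]$. For brevity, we call a smooth projective
variety \emph{semisimple} if it has no odd cohomology and its big quantum cohomology is generically
semisimple. We measure the failure of this property by the \emph{defect}
\[
    \delta(X)=\dim H^\bullet(X,\CC)-p(X)\geq 0,
\]
where $p(X)$ is the number of points in the spectrum of the generic big quantum cohomology algebra.
No convergence of the quantum product is assumed.

\begin{theorem}\label{thm:main}
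The defect extends uniquely to a group homomorphism $\delta\colon\KV\to\ZZ$, and
$\delta(\LL x)=\delta(x)$ for all $x$. In particular, a smooth projective variety whose class is
a polynomial in $\LL$ is semisimple.
\end{theorem}

Thus semisimplicity can be tested by cutting a variety into pieces, even though the pieces have no
quantum cohomology of their own. We use this to prove two further results.

\begin{theorem}\label{thm:keq}
$K$-equivalent smooth projective varieties have equal defects. In particular, if one of them is
semisimple, then so is the other.
\end{theorem}

\begin{theorem}\label{thm:git}
Let a connected reductive group $\sG$ act on a polarized semisimple variety $W$. Assume that the
action on the semistable locus $W^{ss}$ is free and that the torsor $W^{ss}\to W^{ss}/\sG$ is
Zariski locally trivial. Then $W^{ss}/\sG$ is semisimple.
\end{theorem}

Local triviality is automatic for special groups, such as tori and products of general linear,
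special linear and symplectic groups. Theorem~\ref{thm:keq} is what one expects from the crepant
transformation conjecture. Theorem~\ref{thm:git} should be compared with the conjectures of
C.~Teleman and of Iritani--Sanda, see~\cite{Ir25}, and with the results of~\cite{GYY} on simple
wall-crossings.

The deep inputs of the proofs are the decomposition theorems of Iritani~\cite{Ir23} and
Iritani--Koto~\cite{IK}, and F.~Bittner's presentation of $\KV$~\cite{Bit}. The idea of combining the
decomposition theorems with weak factorization belongs to L.~Katzarkov, M.~Kontsevich, T.~Pantev and
T.~Y.~Yu~\cite{KKPY}, who used it to obstruct rationality; $p(X)$ is a numerical shadow of their
atoms. Our use of Bittner's theorem follows the treatment of derived categories by A.~Bondal,
M.~Larsen and V.~Lunts~\cite{BLL}. The blow-ups that relate a cellular variety to projective spaces
have centers over which one has no control, and which need not be semisimple. The point is that
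their contributions to $\delta$ cancel.

We do not prove that cellular varieties have full exceptional collections. For derived categories
the contributions of the centers cannot be cancelled by our method, and we obtain only the much
weaker Proposition~\ref{pr:cat}.

The second section collects notation and the results we quote. In the third section we prove
Theorem~\ref{thm:main}. The fourth and fifth sections treat $K$-equivalence and quotients.
The last section returns to cellular varieties and exceptional collections.

\section{Preliminaries}

\subsection{The Grothendieck ring}
The group $\KV$ is generated by the classes $[X]$ of varieties, subject to the relations
$[X]=[Z]+[X\setminus Z]$ for closed subvarieties $Z\subset X$. The product is induced by the product
of varieties. If $E\to B$ is a Zariski locally trivial fibration with fiber $F$, then $[E]=[B][F]$.

\begin{theorem}[{Bittner, \cite[Section~3]{Bit}}]\label{thm:bittner}
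The group $\KV$ is generated by the isomorphism classes of connected smooth projective varieties,
with defining relations $[\Bl_ZX]-[E]=[X]-[Z]$. Here $Z\subset X$ is a connected smooth closed
subvariety of codimension at least two, and $E$ is the exceptional divisor.
\end{theorem}

Put $\sA=\KV/(\LL-1)$. In this ring $[\Aff^n]=1$, $[\Gm]=0$ and $[\PP^{n-1}]=n$.

\begin{corollary}\label{cor:pres}
The group $\sA$ is generated by the isomorphism classes of connected smooth projective varieties,
with defining relations
\begin{equation}\label{eq:rel}
    [\Bl_ZX]=[X]+(r-1)[Z],\qquad [\PP_X(\CV)]=r[X],
\end{equation}
where $r\geq2$ is the codimension of $Z$, respectively the rank of the vector bundle $\CV$.
\end{corollary}

\begin{proof}
Both relations hold in $\sA$. Conversely, they imply Bittner's relations, since $E$ is a projective
bundle over $Z$. The ideal $(\LL-1)$ is generated as a group by the elements $[X\times\PP^1]-2[X]$,
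and these vanish by the second relation.
\end{proof}

\subsection{Quantum cohomology}
Let $X$ be a connected smooth projective variety, and put $H(X)=H^{\mathrm{even}}(X,\CC)$.
Curve classes are always taken in $H_2(X,\ZZ)$ modulo torsion. Let $t$ be a formal point of $H(X)$.
We write $t'$ for its component in $H^2$ and $t''$ for its component in $H^{\geq4}$.
The big quantum product on $H(X)$ is defined by
\[
    (\alpha\star\beta,\gamma)=\sum_{d}\sum_{m\geq0}\frac{Q^d}{m!}
    \langle\alpha,\beta,\gamma,t,\ldots,t\rangle_{0,m+3,d},
\]
where $d$ runs over effective classes. There are finitely many of those in any bounded range of degrees
with respect to an ample class. Comparing terms of lowest order, one sees that the ring
$K[[Q,t]]$ of such series is a domain for any field $K$.

Let $R_X\subset\CC[[Q,t]]$ be the $\CC$-algebra generated by the structure constants of $\star$, and
let $\QH(X)=(H(X)\otimes R_X,\star)$. By the fundamental class and divisor axioms, every element of
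$R_X$ has the form
\begin{equation}\label{eq:form}
    f=\sum_d Q^d\,e^{\langle t',d\rangle}f_d(t'').
\end{equation}
By the dimension axiom, each $f_d$ is a \emph{polynomial}.

\begin{definition}
Choose an embedding of $R_X$ into an algebraically closed field $\Omega$. Let $p(X)$ be the number of
points of $\Spec(\QH(X)\otimes_{R_X}\Omega)$, and put $\delta(X)=\dim H^\bullet(X,\CC)-p(X)$.
For a disconnected variety both numbers are summed over the components.
\end{definition}

The number $p(X)$ does not depend on the embedding, because it is the rank of the trace form of
$\QH(X)$. Clearly $p(X)\leq\dim H(X)$, with equality if and only if $\QH(X)\otimes\Omega$ is a product
of fields. Hence $\delta(X)\geq0$, and $\delta(X)=0$ if and only if $X$ is semisimple.

\subsection{Decomposition theorems}
We treat two situations at once. In both, $\pi\colon\TX\to X$ is a morphism of connected smooth
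projective varieties and $r\geq2$.
\begin{enumerate}
    \item[(a)] $\TX=\Bl_ZX$, where $Z$ is connected and smooth of codimension $r$. We put $Y_1=X$ and
    $Y_2=\ldots=Y_r=Z$.
    \item[(b)] $\TX=\PP_X(\CV)$, where $\CV$ has rank $r$ and is twisted so that $\CV^*$ is globally
    generated. We put $Y_1=\ldots=Y_r=X$.
\end{enumerate}
Let $\iota_j\colon Y_j\to X$ be the natural embeddings. Let $Q$ be the Novikov variable of $X$, and
let $\tlt$ be a formal point of $H(\TX)$.

\begin{theorem}[Iritani~\cite{Ir23} for (a), Iritani--Koto~\cite{IK} for (b)]\label{thm:dec}
Put $K=\CC((q^{-1/s}))$ for a suitable integer $s>0$, and $S=K[[Q,\tlt\,]]$. There are elements
$\varsigma_j\in H(Y_j)\otimes S$, $j=1,\ldots,r$, with the following properties.
\begin{enumerate}
    \item The Jacobian matrix of $\tlt\mapsto(\varsigma_1,\ldots,\varsigma_r)$ at $Q=\tlt=0$ is
    invertible over $K$.
    \item There is an isomorphism of $S$-algebras
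    \[
        \QH(\TX)\otimes_{R_{\TX}}S\ \simeq\ \prod_{j=1}^r\QH(Y_j)\otimes_{R_{Y_j}}S.
    \]
\end{enumerate}
Here $R_{\TX}\to S$ fixes $\tlt$ and sends the Novikov monomial of a class $d$ to
$Q^{\pi_*d}q^{\ell(d)}$, where $\ell$ is linear and $d\mapsto(\pi_*d,\ell(d))$ is injective.
The map $R_{Y_j}\to S$ substitutes $\varsigma_j$ for $t$ and sends the Novikov monomial of $d$ to
$Q^{\iota_{j*}d}q^{\ell_j(d)}$, where $\ell_j$ is linear.
\end{theorem}

The $H^2$-component of $\varsigma_j$ at $Q=\tlt=0$ involves no positive powers of $q$, so the
substitution in~\eqref{eq:form} makes sense. The cited papers prove more: they decompose the quantum
$D$-modules, odd cohomology included, over a graded completion. The statement above is the resulting
decomposition of algebras, restricted to even classes and even parameters, with the torsion curve
classes specialized to $1$.

\section{The defect}

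Theorem~\ref{thm:dec} evaluates the quantum product of $Y_j$ at a shifted parameter. It also
identifies some Novikov variables, since $H_2(Z)\to H_2(X)$ need not be injective. We first check
that neither operation moves us away from the generic point.

\begin{lemma}\label{lm:inj}
The homomorphisms $R_{\TX}\to S$ and $R_{Y_j}\to S$ are injective.
\end{lemma}

\begin{proof}
The first one sends distinct monomials to distinct monomials.

For the second, fix an ample class $\omega$ on $X$. Its restriction to $Y_j$ is ample.
Let $f\in R_{Y_j}$ be a nonzero element, written as in~\eqref{eq:form}. Let $e$ be the smallest
$\omega$-degree of a class $d$ with $f_d\neq0$, and let $D$ be the finite set of classes of degree $e$
with $f_d\neq 0$. Put $\sigma=\varsigma_j|_{Q=0}$. The part of the image of $f$ that has
$\omega$-degree $e$ in $Q$ equals
\begin{equation}\label{eq:lead}
    \sum_{d\in D}Q^{\iota_{j*}d}\,q^{\ell_j(d)}\,e^{\langle\sigma',d\rangle}f_d(\sigma'').
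\end{equation}
Write $\sigma=a+u$, where $a=\sigma|_{\tlt=0}\in H(Y_j)\otimes K$. By the first part of
Theorem~\ref{thm:dec}, the coordinates of $u$ are part of a system of formal coordinates of
$K[[\tlt\,]]$. Setting $Q=1$ in the finite sum~\eqref{eq:lead}, we get
\[
    \sum_{d\in D}c_d\,e^{\langle u',d\rangle}f_d(a''+u''),\qquad c_d\in K^\times.
\]
The translated polynomials $f_d(a''+u'')\in K[u'']$ are nonzero. Distinct classes $d$ define distinct
linear forms on $H^2(Y_j,\CC)$, so the exponentials $e^{\langle u',d\rangle}$ are linearly independent
over $K[u'']$. Hence~\eqref{eq:lead} does not vanish.
\end{proof}

\begin{proposition}\label{pr:add}
In the situations \textup{(a)} and \textup{(b)} one has, respectively,
\[
    \delta(\Bl_ZX)=\delta(X)+(r-1)\delta(Z),\qquad\delta(\PP_X(\CV))=r\,\delta(X).
\]
\end{proposition}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of the domain $S$. By Lemma~\ref{lm:inj},
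it can be used to compute $p(\TX)$ and all the $p(Y_j)$. Tensoring the isomorphism of
Theorem~\ref{thm:dec} with $\Omega$ and counting points, we get $p(\TX)=\sum_jp(Y_j)$. The total
dimension of cohomology satisfies the same identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{pr:add}, the defect respects the relations~\eqref{eq:rel}. By
Corollary~\ref{cor:pres}, it defines a homomorphism $\sA\to\ZZ$. This gives the required extension,
which is unique because smooth projective varieties generate $\KV$. The defect of a point is zero.
Thus $\delta(\LL^n)=0$ for all $n\geq0$, and $\delta$ vanishes on $\ZZ[\LL]$.
\end{proof}

\begin{corollary}\label{cor:first}
Let $X$ and $Y$ be smooth projective varieties.
\begin{enumerate}
    \item If $\LL^n([X]-[Y])=0$ for some $n$, then $\delta(X)=\delta(Y)$.
    \item If $X\to Y$ is a Zariski locally trivial fibration whose fiber is cellular with $N$ cells,
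    then $\delta(X)=N\delta(Y)$. So $X$ is semisimple if and only if $Y$ is.
    \item If a torus $\sT$ acts on $X$, then $\delta(X)=\delta(X^\sT)$. So $X$ is semisimple if and only
    if every component of $X^\sT$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two statements are immediate. For the third, choose a one-parameter subgroup with fixed
locus $X^\sT$. By Bia{\l}ynicki-Birula's theorem~\cite{BB}, one has $[X]=\sum_F\LL^{n_F}[F]$, where $F$
runs over the components of $X^\sT$. These are smooth and projective, so their defects are nonnegative.
\end{proof}

\begin{example}
The defect is not determined by the Hodge structure. Suppose that $K_X$ is nef. Then the dimension axiom
shows that $H^{\geq a}\star H^{\geq b}\subset H^{\geq a+b}$. So the classes of positive degree span a
nilpotent ideal, and $p(X)=1$. For instance, a minimal surface of general type with $p_g=q=0$ and
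$K^2=1$ has defect $10$. The blow-up of $\PP^5$ along it is a rational variety with only $(p,p)$-classes,
and it has defect $20$. By Theorem~\ref{thm:main}, no product of this variety with an affine space is
cellular.
\end{example}

\section{$K$-equivalent varieties}

Connected smooth projective varieties $X$ and $Y$ are \emph{$K$-equivalent} if there are birational
morphisms $W\to X$ and $W\to Y$ from a smooth projective variety with $K_{W/X}=K_{W/Y}$.
Motivic integration shows that $[X]=[Y]$ in a completion of $\KV[\LL^{-1}]$. This is of no use to us,
because $\LL-1$ is invertible there. We use instead the analogue, with values in $\sA\otimes\QQ$, of the
stringy Euler number of Denef--Loeser~\cite{DL} and V.~Batyrev~\cite{Bat}. Proving its invariance by weak
factorization is a known device, see for instance~\cite{Alu}.

Let $W\to X$ be a birational morphism of smooth projective varieties. Let $E=\bigcup_iE_i$ be a simple
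normal crossing divisor on $W$ containing the exceptional locus. Write $K_{W/X}=\sum_i(b_i-1)E_i$, so
that $b_i\geq1$. For a set of indices $I$, possibly empty, let $E_I^\circ\subset W$ be the set of points
that lie on $E_i$ exactly for $i\in I$. Put
\[
    \Sigma_X(W,E)=\sum_I\,[E_I^\circ]\prod_{i\in I}\frac1{b_i}\ \in\ \sA\otimes\QQ.
\]

\begin{lemma}\label{lm:blow}
Let $\pi\colon W'\to W$ be the blow-up of a connected smooth subvariety $Z$ that has normal crossings
with $E$, and let $E'=\pi^{-1}(E\cup Z)$. Then $\Sigma_X(W',E')=\Sigma_X(W,E)$.
\end{lemma}

\begin{proof}
If $Z$ is a divisor, we either change nothing or add to $E$ a component with $b=1$, and the claim is
clear. Assume that $Z$ has codimension $r\geq2$. Let $I_0=\{i\mid Z\subset E_i\}$ and $k=|I_0|$.
The number attached to the new exceptional divisor is
\[
    b=r-k+\sum_{i\in I_0}b_i.
\]
Nothing changes away from $Z$, so we fix $I\supseteq I_0$ and work over $Z_I=Z\cap E_I^\circ$.

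The fibers of $\pi$ over $Z_I$ are projective spaces $\PP^{r-1}$. They are contained in the strict
transforms of the $E_i$ with $i\in I\setminus I_0$. The strict transforms of the $E_i$ with $i\in I_0$ cut
out $k$ independent hyperplanes in each fiber, and this configuration is Zariski locally trivial over
$Z_I$. For $J\subseteq I_0$, consider the set of points of a fiber that lie exactly on the hyperplanes
indexed by $J$. If $J=I_0$, it is $\PP^{r-k-1}$ and has class $r-k$ in $\sA$. Otherwise it is
$\Aff^{r-k}\times\Gm^{k-|J|-1}$, whose class is $1$ if $|J|=k-1$ and $0$ if $|J|<k-1$.
So the contribution of $\pi^{-1}(Z_I)$ to $\Sigma_X(W',E')$ is
\[
    [Z_I]\cdot\frac1b\cdot\Big(r-k+\sum_{j\in I_0}b_j\Big)\prod_{i\in I}\frac1{b_i}
    =[Z_I]\prod_{i\in I}\frac1{b_i}.
\]
This is the contribution of $Z_I$ to $\Sigma_X(W,E)$.
\end{proof}

\begin{proposition}\label{pr:stringy}
One has $\Sigma_X(W,E)=[X]$ in $\sA\otimes\QQ$.
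\end{proposition}

\begin{proof}
Identify $U=W\setminus E$ with an open subset of $X$. Apply Hironaka's principalization to the ideal of
$X\setminus U$. We get a morphism $X'\to X$ that is a composition of blow-ups as in
Lemma~\ref{lm:blow}, starting from the empty divisor and ending with the divisor $E'=X'\setminus U$.
Divisorial centers are allowed here. Therefore $\Sigma_X(X',E')=\Sigma_X(X,\varnothing)=[X]$.

By the weak factorization theorem~\cite[Theorem~0.3.1]{AKMW}, the varieties $X'$ and $W$ are connected by
a chain of blow-ups and blow-downs with smooth centers disjoint from $U$. Each variety in the chain has a
projective morphism to $X'$ or to $W$, and hence to $X$. In each of them the complement of $U$ is a simple
normal crossing divisor, and the centers have normal crossings with it. Lemma~\ref{lm:blow} now gives
$\Sigma_X(W,E)=\Sigma_X(X',E')$.
\end{proof}

\begin{corollary}\label{cor:tors}
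If $X$ and $Y$ are $K$-equivalent, then $[X]-[Y]$ is a torsion element of $\sA$.
\end{corollary}

\begin{proof}
After blowing up $W$ further, we may assume that the exceptional loci of both morphisms lie in a simple
normal crossing divisor $E$. The equality $K_{W/X}=K_{W/Y}$ persists, so $\Sigma_X(W,E)=\Sigma_Y(W,E)$.
Now apply Proposition~\ref{pr:stringy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:keq}]
The homomorphism $\delta\colon\sA\to\ZZ$ kills torsion elements.
\end{proof}

\section{Quotients}

In the situation of Theorem~\ref{thm:git} one has $[W^{ss}]=[W^{ss}/\sG]\,[\sG]$. This says nothing about
the quotient, because $[\sG]=0$ in $\sA$ for nontrivial $\sG$. We therefore cut $W^{ss}$ into pieces
equivariantly with respect to a maximal torus $\sT\subset\sG$, and divide by $\sT$ before setting $\LL=1$.

Let $K_0^\sT$ be the Grothendieck group of varieties with a $\sT$-action, with scissor relations for
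invariant closed subvarieties. In a $\sT$-variety $Y$ the points with trivial stabilizer form an open
subset. By Rosenlicht's theorem on generic quotients and Hilbert's Theorem~90, this subset is a finite
disjoint union of invariant locally closed subvarieties of the form $\sT\times B_i$.
Two such decompositions have a common refinement. So $[Y]\mapsto\sum_i[B_i]$ defines a homomorphism
\[
    \rho\colon K_0^\sT\to\KV.
\]
Below, the class of a vector bundle means the class of its total space.

\begin{lemma}\label{lm:attr}
Let $\sT$ act on a smooth projective variety $W$, and let $\lambda$ be a one-parameter subgroup of $\sT$.
Let $Z$ be a component of $W^\lambda$, let $\pi\colon Y\to Z$ be its attracting set, and let $\CN^+$ be the
normal bundle of $Z$ in $Y$. Then for any equivariant vector bundle $\CV$ on $W$ and any invariant open
subset $Z^\circ\subset Z$ one has
\[
    \big[\CV|_{\pi^{-1}(Z^\circ)}\big]=\big[(\CV\oplus\CN^+)|_{Z^\circ}\big]\quad\text{in }K_0^\sT.
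\]
\end{lemma}

\begin{proof}
By Sumihiro's theorem, $Z$ is covered by invariant affine open subsets $Z'$. It suffices to show that over
each $Z'$ the two total spaces are equivariantly isomorphic as $Z'$-schemes.

By~\cite{BB}, we have $\pi^{-1}(Z')=\Spec B$, where $B$ is a smooth domain, nonnegatively graded by
$\lambda$, with $B_0=\CO(Z')$. Choose a $\sT$-equivariant $B_0$-linear splitting of $B_+\to B_+/B_+^2$.
The induced map $\Sym_{B_0}(B_+/B_+^2)\to B$ is surjective by the graded Nakayama lemma. It is an
isomorphism, since both sides are domains of the same dimension. Similarly, let $M$ be the module of
sections of $\CV$ over $\Spec B$. An equivariant splitting of $M\to M/B_+M$ gives a surjection
$B\otimes_{B_0}(M/B_+M)\to M$ of projective modules of equal rank, and hence an isomorphism.
\end{proof}

Let $M(W)\subset K_0^\sT$ be the subgroup generated by the classes $[F\times V]$, where $F$ is a component
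of $W^\sT$ with the trivial action and $V$ is a representation of $\sT$. This subgroup is stable under
multiplication by representations of $\sT$ and under twisting the action by automorphisms of $\sT$.

\begin{proposition}\label{pr:ss}
Let a connected reductive group $\sG$ with maximal torus $\sT$ act on a smooth projective variety $W$ with
an ample linearization. Then $[\CV|_{W^{ss}}]\in M(W)$ for every $\sG$-equivariant vector bundle $\CV$
on $W$.
\end{proposition}

\begin{proof}
We use induction on $\dim W$, for all groups at once. We may assume that $W$ is connected and that
$W^{ss}$ is nonempty. Lemma~\ref{lm:attr} for a generic $\lambda$ expresses $[\CV]$ as a sum of classes
of equivariant bundles on the components of $W^\sT$. Each of those is a direct sum of weight subbundles,
which are Zariski locally trivial. So $[\CV]\in M(W)$.

By F.~Kirwan~\cite[Sections~12 and~13]{Kir}, the complement of $W^{ss}$ is a finite disjoint union of
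locally closed subvarieties of the form
\[
    S\simeq\sG\times_\sP\pi^{-1}(Z^{ss}).
\]
Here $Z$ and $\pi$ are as in Lemma~\ref{lm:attr} for some $\lambda$, and $\sP$ is the parabolic subgroup of
$\lambda$. The set $Z^{ss}$ is the semistable locus of the Levi subgroup $\sL\supset\sT$ for a suitable ample
linearization on $Z$. It remains to show that $[\CV|_S]\in M(W)$ for each nonempty $S$.

The projection $S\to\sG/\sP$ is trivial over each Bruhat cell. More precisely, the preimage of the cell of
a Weyl group element $w$ is $\sU_w\times\pi^{-1}(Z^{ss})$, where the unipotent group $\sU_w$ is isomorphic
as a $\sT$-variety to a representation, and the action of $\sT$ on the second factor is twisted by $w$.
Since $\CV$ is $\sG$-equivariant, its total space has the same description. So it is enough to consider the
class
\[
    \big[\CV|_{\pi^{-1}(Z^{ss})}\big]=\big[(\CV\oplus\CN^+)|_{Z^{ss}}\big].
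\]
The bundle $\CV\oplus\CN^+$ on $Z$ is $\sL$-equivariant, and $\dim Z\leq\dim S<\dim W$. By induction, this
class lies in $M(Z)$. Finally, $M(Z)\subset M(W)$, because the components of $Z^\sT$ are components of
$W^\sT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:git}]
The quotient $X=W^{ss}/\sG$ is smooth and projective. The morphism $W^{ss}/\sT\to X$ is Zariski locally
trivial with fiber $\sG/\sT$. This fiber is an affine bundle over the flag variety, so its class in $\sA$
is the order $N$ of the Weyl group. Thus $\rho([W^{ss}])=N[X]$ in $\sA$.

A representation $V$ of $\sT$ is a union of coordinate tori. On each of them $\sT$ acts either freely,
with a torus as the quotient, or with a nontrivial kernel. Hence $\rho([F\times V])\in[F]\cdot\ZZ[\LL]$.
Proposition~\ref{pr:ss} with $\CV=0$ now gives
\[
    N\delta(X)=\sum_Fn_F\,\delta(F)
\]
for some integers $n_F$, where $F$ runs over the components of $W^\sT$. Since $W$ is semisimple, all the
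$\delta(F)$ vanish by Corollary~\ref{cor:first}. Therefore $\delta(X)=0$.
\end{proof}

\section{Cellular varieties}

Before finishing the proof of Conjecture~\ref{conj}, we record what the same relations give for derived
categories. The first part of the next statement is a reformulation of an observation from~\cite{BLL}.

\begin{proposition}\label{pr:cat}
Let $X$ and $Y$ be connected smooth projective varieties. In each of the following cases there are a smooth
projective variety $W$, possibly disconnected, and a finite list $\mathcal{J}$ of derived categories of
smooth projective varieties, such that $D^b(W)$ has two semi-orthogonal decompositions with the stated
components, taken in some order.
\begin{enumerate}
    \item If $X$ is cellular with $N$ cells, the first consists of $\mathcal{J}$ and $D^b(X)$, and the
    second consists of $\mathcal{J}$ and $N$ exceptional objects.
    \item If $X$ and $Y$ are $K$-equivalent, then for some $m\geq1$ the first consists of $\mathcal{J}$ and
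    $m$ copies of $D^b(X)$, and the second consists of $\mathcal{J}$ and $m$ copies of $D^b(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Work in the free abelian group on connected smooth projective varieties. Put $x=[X]$ and
$y=N[\mathrm{pt}]$ in the first case. In the second, put $x=m[X]$ and $y=m[Y]$, with $m$ given by
Corollary~\ref{cor:tors}. Then $x=y$ in $\sA$. By Corollary~\ref{cor:pres}, there are relations $[W_i]=a_i$
and $[W'_j]=a'_j$ of the form~\eqref{eq:rel} such that
\begin{equation}\label{eq:free}
    x+\sum_ia_i+\sum_j[W'_j]=y+\sum_i[W_i]+\sum_ja'_j
\end{equation}
in the free group. Let $W$ be the disjoint union of the terms of $y$, the $W_i$ and the $W'_j$. Let
$\mathcal{J}$ consist of the derived categories of the terms of $\sum a_i+\sum[W'_j]$.
By D.~Orlov's theorems~\cite{Orl}, each relation~\eqref{eq:rel} comes from a semi-orthogonal decomposition.
Decomposing the categories $D^b(W'_j)$ and using~\eqref{eq:free}, we get the first decomposition of $D^b(W)$.
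Decomposing the categories $D^b(W_i)$ instead, we get the second.
\end{proof}

We do not know how to remove $\mathcal{J}$ from the first statement. On the quantum side there is no such
difficulty, because the defect is an integer and its vanishing is exactly the property in question.

\begin{proof}[Proof of Conjecture~\ref{conj}]
If $X$ is the disjoint union of cells of dimensions $n_1,\ldots,n_N$, then $[X]=\sum_i\LL^{n_i}$.
By Theorem~\ref{thm:main}, $X$ is semisimple.
\end{proof}

\begin{remark}
The proof applies equally to varieties stratified by products $\Aff^a\times\Gm^b$. It uses no group action.
For example, it covers the quiver Grassmannians of rigid representations of Dynkin and affine quivers, which
are smooth, projective and cellular~\cite{CEFR}. For $\sG/\sP$ it gives a proof of the semisimplicity
theorem of~\cite{LLYZ}, in its formal version, that needs only the Bruhat decomposition.

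It also follows that the first part of Dubrovin's conjecture holds for a smooth projective cellular variety
if and only if that variety has a full exceptional collection. In particular, the folklore conjecture on
cellular varieties is a special case of Dubrovin's conjecture in Bayer's form.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, J.~W{\l}odarczyk,
\emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{Alu} P.~Aluffi, \emph{Modification systems and integration in their Chow groups},
Selecta Math. \textbf{11} (2005), 155--202.

\bibitem{Bat} V.~Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities},
in: Integrable systems and algebraic geometry, World Scientific, 1998, 1--32.

\bibitem{Bay} A.~Bayer, \emph{Semisimple quantum cohomology and blowups},
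Int. Math. Res. Not. (2004), no.~40, 2069--2083.

\bibitem{Bei} A.~Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra},
Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups},
Ann. of Math. \textbf{98} (1973), 480--497.

\bibitem{Bit} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero},
Compos. Math. \textbf{140} (2004), 1011--1032.

\bibitem{BLL} A.~Bondal, M.~Larsen, V.~Lunts, \emph{Grothendieck ring of pretriangulated categories},
Int. Math. Res. Not. (2004), no.~29, 1461--1495.

\bibitem{CEFR} G.~Cerulli Irelli, F.~Esposito, H.~Franzen, M.~Reineke,
\emph{Cell decompositions and algebraicity of cohomology for quiver Grassmannians},
Adv. Math. \textbf{379} (2021), 107544.

\bibitem{DL} J.~Denef, F.~Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et
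modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992), 705--720.

\bibitem{Dub} B.~Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds},
Proc. ICM (Berlin, 1998), Vol.~II, 315--326.

\bibitem{Fon} A.~Fonarev, \emph{On a conjecture of Kuznetsov and Polishchuk}, arXiv preprint, 2015.

\bibitem{GYY} Z.~Gu, S.~Yu, T.~Y.~Yu, \emph{Quantum cohomology of variations of GIT and flips},
arXiv preprint, 2025.

\bibitem{Ir07} H.~Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz},
J. Reine Angew. Math. \textbf{610} (2007), 29--69.

\bibitem{Ir23} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{Ir25} H.~Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.

\bibitem{IK} H.~Iritani, Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem{Kap} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces},
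Invent. Math. \textbf{92} (1988), 479--508.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu,
\emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry},
Mathematical Notes \textbf{31}, Princeton University Press, 1984.

\bibitem{KP} A.~Kuznetsov, A.~Polishchuk, \emph{Exceptional collections on isotropic Grassmannians},
J. Eur. Math. Soc. \textbf{18} (2016), 507--574.

\bibitem{LLYZ} C.~Li, Z.~Liu, T.~Y.~Yu, C.~Zhang,
\emph{Convergence and semisimplicity of big quantum cohomology of flag varieties}, arXiv:2610.28418.

\bibitem{Orl} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of
coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 133--141.

\bibitem{SvdK} A.~Samokhin, W.~van der Kallen, \emph{Highest weight category structures on $\mathrm{rep}(B)$
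and full exceptional collections on generalized flag varieties over $\ZZ$}, arXiv:2407.13653.

\end{thebibliography}

\end{document}
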